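\documentclass[11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\irr}{\operatorname{irr}}
\newcommand{\sirr}{\operatorname{stab.irr}}
\newcommand{\cores}{\operatorname{cor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
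\newcommand{\GL}{\operatorname{GL}}

\title[Degrees of irrationality]{Unbounded degrees of irrationality in Noether's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a faithful representation of a finite group $G$. Noether asked whether $V/G$ is rational, and Saltman showed that this can fail over $\C$. We prove that the failure is unbounded. For every prime $p$ and every integer $m\geq 1$, we give an explicit $p$-group $G$ of nilpotency class two such that $V/G$ has degree of irrationality greater than $m$, even after taking the product with an arbitrary variety. When $p>2m+1$, the group has order $p^{8m}$. The proof bounds the degree of irrationality from below by cup products of unramified classes, and detects these products by $p$-adic exponentials.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

All varieties are irreducible and defined over $\C$, unless another ground field is named.

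\medskip

Let $G$ be a finite group and $k$ a field, and let $k(G):=k(x_g\mid g\in G)^G$ be the field of invariants of the regular representation. Noether's problem \cite{Noe18} asks whether $k(G)$ is purely transcendental over $k$. Swan \cite{Swa69} gave counterexamples over $\Q$. Saltman \cite{Sal84} gave counterexamples over $\C$, and further ones were found by Bogomolov \cite{Bog88} and Peyre \cite{Pey08}; see \cite{CTS07} for a survey. This paper concerns how far from rational these fields can be. Recall that the \emph{degree of irrationality} $\irr(X)$ of a variety $X$ is the least degree of a dominant rational map $X\dashrightarrow \bP^{\dim(X)}$, and that the \emph{stable degree of irrationality} is $\sirr(X):=\min_{r\geq 0}\irr(X\times \bP^r)$ (see \cite{BDELU17,CM25}). Likewise, $\irr(k(G))$ denotes the least degree of $k(G)$ over a purely transcendental extension of $k$.

Leshin \cite{Les} proposed $\irr(k(G))$ as a measure of the failure of Noether's problem, and studied it for abelian groups. The following basic question was left open.

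\begin{question}\label{ques: bounded}
Fix a field $k$ of characteristic zero. Is $\irr(k(G))$ bounded as $G$ ranges over all finite groups?
\end{question}

By Hilbert's irreducibility theorem, $G$ is a Galois group over some number field of degree $\irr(\Q(G))$. So a positive answer for $k=\Q$ would rescue much of Noether's approach to the inverse Galois problem: it would realize all finite groups over number fields of bounded degree.

To our knowledge, no lower bound greater than two was known for $\irr(\C(G))$. The following remarks explain the difficulty.

\begin{remark}\label{rem: earlier methods}
Let $V$ be a faithful representation of $G$.
\begin{enumerate}
\item Most lower bounds for the degree of irrationality come from holomorphic forms \cite{AP92,BDELU17}. Since $V/G$ is unirational, its smooth projective models have no nonzero holomorphic forms of positive degree.
\item The first rationally connected varieties with arbitrarily large degree of irrationality were found by Chen and Stapleton \cite{CS20}. They proved that $\irr(X)\geq \sqrt{n}/4$ for a very general Fano hypersurface $X$ of fixed index and large dimension $n$. Their method bounds the degrees of maps to ruled varieties. It does not apply to $V/G$, which is itself ruled.
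\item The examples of Saltman and Bogomolov are detected by the unramified Brauer group. The nonvanishing of this group only gives $\irr\geq 2$, as the Artin--Mumford double solid \cite{AM72} shows.
\end{enumerate}
\end{remark}

Our main result gives a negative answer to Question~\ref{ques: bounded}. We write $v_p$ for the $p$-adic valuation.

\begin{theorem}\label{thm: main}
For every prime power $p^e>1$, there is an explicit group $P$ of order $p^{8e}$ and nilpotency class two with the following property. Let $m$ be a positive integer such that
\begin{equation}\label{eq: range}
v_p(m!)+\frac{2m}{p-1}<e,
\end{equation}
and let $V$ be a faithful representation of the direct product $G=P^m$. Then
$$\irr\big((V/G)\times T\big)\geq m+1$$
for every variety $T$. In particular, $\sirr(V/G)\geq m+1$.
\end{theorem}

The group $P$ is a subgroup of a product of four Heisenberg groups (see Example~\ref{ex: main group}). Condition \eqref{eq: range} holds when $e=1$ and $p>2m+1$, and it holds for any $p$ once $e\geq 3m/(p-1)$. This gives the following.

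\begin{corollary}\label{cor: main}
The following statements hold.
\begin{enumerate}
\item Let $p$ be a prime and $m$ a positive integer. There is a $p$-group $G$ of nilpotency class two such that $\irr(k(G))>m$ for every field $k$ of characteristic zero.
\item If $p$ is allowed to depend on $m$, then the group in (1) can be chosen of order at most $(4m+2)^{8m}$.
\item There are finite subgroups $G_n\subset \GL(n,\C)$ such that
$$\sirr(\C^n/G_n)\geq (1-o(1))\sqrt{n/8}\qquad (n\to\infty).$$
\end{enumerate}
\end{corollary}

In particular, Lüroth's problem also fails by an unbounded amount: the varieties $\C^n/G_n$ are unirational, and the bound in (3) has the same order of growth as that of \cite{CS20}. We note that the degree of irrationality remains unbounded among groups with a bounded number of generators (see Proposition~\ref{prop: wreath}).

\medskip

The proof has two ingredients. The first is a lower bound in terms of the ring structure of unramified cohomology, whose definition is recalled in Section~\ref{sect: prelim}.

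\begin{theorem}[Theorem~\ref{thm: cup length}]\label{thm: cup length intro}
Let $X$ be a variety and $N$ a positive integer. Suppose that there are classes $\gamma_1,\dots,\gamma_m\in H^*_{\nr}(\C(X),\Z/N)$ of positive even degrees such that
$$m!\cdot\gamma_1\cup\cdots\cup\gamma_m\neq 0.$$
Then $\irr(X)\geq m+1$.
\end{theorem}

Theorem~\ref{thm: cup length intro} is an analogue, with torsion coefficients, of the inequality of Alzati and Pirola for holomorphic forms \cite{AP92} and of the inequality of Berstein and Edmonds for branched coverings \cite{BE78}. Its proof uses the classical recursion of Frobenius for traces, which Gugnin \cite{Gug11} applied to branched coverings in topology.

The second ingredient supplies nonzero products. Unramified Brauer classes on $V/G$ are easy to produce by Bogomolov's criterion \cite{Bog88}. The difficulty is that Galois cohomology of function fields has no Künneth formula, so their external products could vanish at the generic point, and residues cannot detect unramified classes. We prove nonvanishing for a large family of groups. Call a central extension of $(\Z/p^e)^r$ by $(\Z/p^e)^s$ \emph{anisotropic} if its commutator pairing, reduced modulo $p$, does not vanish identically on any two-dimensional subspace of $\F_p^r$.

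\begin{theorem}[Theorem~\ref{thm: general}]\label{thm: nonvanishing intro}
Let $P$ be an anisotropic central extension of $(\Z/p^e)^r$ by $(\Z/p^e)^s$ with $s\leq 2r-4$. Assume \eqref{eq: range}, and let $V$ be a faithful representation of $G=P^m$. Then there are classes $\gamma_1,\dots,\gamma_m\in H^2_{\nr}(\C(V)^G,\Z/p^e)$ such that $m!\cdot\gamma_1\cup\cdots\cup\gamma_m\neq 0$.
\end{theorem}

To prove this, we evaluate the product on a $G$-torsor over a field of $p$-adic analytic functions. The inequality $s\leq 2r-4$ provides an isotropic plane over $\C_p$, although there is none over $\F_p$. Exponentiating the coordinates of this plane gives the torsor, and the product is then detected by a Jacobian determinant. The use of $p$-adic differential forms to detect cohomology classes at the generic point goes back to Bloch and Kato \cite{BK86} and Bloch and Esnault \cite{BEs96}, and was taken further by Farb, Kisin and Wolfson \cite{FKW24}. The exponential map that we need is an elementary relative of Kurihara's \cite{Kur98}.

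\section{Preliminary results}\label{sect: prelim}

For Galois cohomology and residues we follow \cite{CT95} and \cite[Part~I]{GMS03}. We fix a positive integer $N$ and a primitive $N$-th root of unity in $\C$, which identifies $\mu_N$ with $\Z/N$. For a field $F\supset\C$ with absolute Galois group $\Gamma_F$, we write $H^n(F):=H^n(\Gamma_F,\Z/N)$. The Kummer class of $f\in F^\times$ is denoted by $(f)\in H^1(F)=\Hom(\Gamma_F,\Z/N)$. All homomorphisms from $\Gamma_F$ are continuous.

Let $\nu$ be a discrete valuation of rank one on $F$ that is trivial on $\C$, with uniformizer $\pi$, residue field $\kappa$ and completion $F_\nu\cong\kappa((\pi))$. Every class in $H^n(F_\nu)$ can be written uniquely as
\begin{equation}\label{eq: local decomposition}
\gamma'+(\pi)\cup\gamma'',\qquad \gamma'\in H^n(\kappa),\quad \gamma''\in H^{n-1}(\kappa).
\end{equation}
The \emph{residue} $\partial_\nu\gamma$ of $\gamma\in H^n(F)$ is the component $\gamma''$ of its restriction to $F_\nu$. The class $\gamma$ is \emph{unramified} if $\partial_\nu\gamma=0$ for all such $\nu$. The unramified classes form a group $H^n_{\nr}(F)=H^n_{\nr}(F,\Z/N)$.

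We shall use the following standard facts.

\begin{lemma}\label{lem: facts}
Let $K$ be a finitely generated extension of $\C$.
\begin{enumerate}
\item $H^*_{\nr}(K)$ is a subring of $H^*(K)$.
\item If $K'/K$ is a finite extension, then the corestriction $\cores_{K'/K}$ maps $H^n_{\nr}(K')$ into $H^n_{\nr}(K)$.
\item If $K$ is rational, or more generally retract rational, then $H^n_{\nr}(K)=0$ for all $n>0$.
\item Let $W$ be an integral $K$-variety with a smooth closed point of degree prime to $N$. Then $H^*(K)\to H^*(K(W))$ is injective.
\item Let $V$ be a faithful representation of a finite group $G$, let $K=\C(V)^G$, and let $\rho_V:\Gamma_K\to G$ be the surjection defined by $\C(V)/K$. If $c\in H^n(G,\Z/N)$ and $\rho_V^*c=0$, then $\rho^*c=0$ for every field $L\supset\C$ and every homomorphism $\rho:\Gamma_L\to G$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because $H^*(\kappa)$ is a subring of $H^*(F_\nu)$ in \eqref{eq: local decomposition}. (2) follows from the formula $\partial_\nu\circ\cores=\sum_{\nu'\mid\nu}\cores\circ\,\partial_{\nu'}$; see \cite[Part~I, \S8]{GMS03}. For (3), see \cite[\S1]{CTO89} and \cite[\S2]{Mer08}.

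For (4), let $K'$ be the residue field of the given point. The completed local ring at this point is a power series ring over $K'$, so $K(W)$ embeds over $K$ into an iterated Laurent series field $K'((t_1))\cdots((t_l))$. The map from $H^*(K')$ to the cohomology of this field is injective by \eqref{eq: local decomposition}. The map $H^*(K)\to H^*(K')$ is injective since $[K':K]$ is prime to $N$.

Finally, $\rho_V$ is a versal $G$-torsor, so (5) is a case of \cite[Part~I, Theorem~12.3]{GMS03}.
\end{proof}

In the rest of this section, $N=p^e$ is a prime power. We write $x_1,\dots,x_r$ for the coordinate characters of $(\Z/N)^r$.

\begin{definition}\label{defn: anisotropic}
Consider a central extension
\begin{equation}\label{eq: extension}
1\to(\Z/N)^s\to P\to(\Z/N)^r\to 1,\qquad r\geq 2.
\end{equation}
Its commutator pairing consists of $s$ alternating forms on $(\Z/N)^r$. We choose lifts of these forms to alternating forms on $\Z^r$,
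$$\omega^i(z,w)=\sum_{a<b}\omega^i_{ab}\,(z_aw_b-z_bw_a),\qquad \omega^i_{ab}\in\Z,\quad 1\leq i\leq s.$$
We say $P$ is \emph{anisotropic of type $(r,s)$} if for any two linearly independent vectors $z,w\in\F_p^r$, there is an index $i$ with $\omega^i(z,w)\neq 0$ in $\F_p$.
\end{definition}

\begin{lemma}\label{lem: lifting}
Let $P$ be a central extension as in \eqref{eq: extension}, and let $F\supset\C$ be a field. A homomorphism $\rho=(\rho_1,\dots,\rho_r):\Gamma_F\to(\Z/N)^r$ lifts to $P$ if and only if
\begin{equation}\label{eq: relations}
\sum_{a<b}\omega^i_{ab}\,\rho_a\cup\rho_b=0\quad\text{in } H^2(F)\qquad\text{for } 1\leq i\leq s.
\end{equation}
\end{lemma}

\begin{proof}
Let $c_1,\dots,c_s\in H^2((\Z/N)^r,\Z/N)$ be the components of the class of \eqref{eq: extension}. Then $\rho$ lifts if and only if $\rho^*c_i=0$ for all $i$. The extension with class $x_a\cup x_b$ has commutator pairing $z_aw_b-z_bw_a$. Hence
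$$c_i':=c_i-\sum_{a<b}\omega^i_{ab}\,x_a\cup x_b$$
is the class of an abelian extension of $(\Z/N)^r$ by $\Z/N$. Such an extension is killed by $N^2$, so it splits after pulling back to $(\Z/N^2)^r$. By Kummer theory, $\rho$ lifts to $(\Z/N^2)^r$. Thus $\rho^*c_i'=0$, and $\rho^*c_i$ is the left hand side of \eqref{eq: relations}.
\end{proof}

The next lemma is an instance of Bogomolov's criterion \cite{Bog88}. We include the short proof.

\begin{lemma}\label{lem: unramified}
Let $P$ be anisotropic, and let $F\supset\C$ be a field. If $\rho:\Gamma_F\to(\Z/N)^r$ lifts to $P$, then $\rho_a\cup\rho_b\in H^2_{\nr}(F)$ for all $a,b$.
\end{lemma}

\begin{proof}
We first claim that if $z,w\in(\Z/N)^r$ satisfy $\omega^i(z,w)=0$ for all $i$, then $z_aw_b-z_bw_a=0$ for all $a,b$. Lift $z,w$ to $\Z^r$, and choose a direct summand of $\Z^r$ of rank two containing the lifts, with basis $z_0,w_0$. Then $z\wedge w=n\cdot z_0\wedge w_0$ for some integer $n$. The vectors $z_0,w_0$ are linearly independent modulo $p$, so some $\omega^i(z_0,w_0)$ is prime to $p$. Since $N$ divides $\omega^i(z,w)=n\cdot\omega^i(z_0,w_0)$, it divides $n$. The claim follows.

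Now let $\nu$ be a discrete valuation on $F$ that is trivial on $\C$. Over $F_\nu$, write $\rho_a=\bar\rho_a+z_a\cdot(\pi)$ with $\bar\rho_a\in H^1(\kappa)$ and $z_a\in\Z/N$. Since $(\pi)\cup(\pi)=(\pi)\cup(-1)=0$, we have
$$\partial_\nu(\rho_a\cup\rho_b)=z_a\bar\rho_b-z_b\bar\rho_a\in\Hom(\Gamma_\kappa,\Z/N).$$
Let $g\in\Gamma_\kappa$ and put $w:=(\bar\rho_1(g),\dots,\bar\rho_r(g))$. Applying $\partial_\nu$ to \eqref{eq: relations} and evaluating at $g$, we get $\omega^i(z,w)=0$ for all $i$. By the claim, $\partial_\nu(\rho_a\cup\rho_b)$ vanishes at $g$. As $g$ is arbitrary, the residue is zero.
\end{proof}

\section{Cup products and degrees of maps: Proof of Theorem~\ref{thm: cup length intro}}

In this section, $N$ is any positive integer. By Lemma~\ref{lem: facts}(3), the following statement implies Theorem~\ref{thm: cup length intro}.

\begin{theorem}\label{thm: cup length}
Let $K/K_0$ be a finite extension of finitely generated fields over $\C$, such that $H^n_{\nr}(K_0)=0$ for all even $n>0$. If $[K:K_0]\leq m$, then
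$$m!\cdot\gamma_1\cup\cdots\cup\gamma_m=0$$
for all classes $\gamma_1,\dots,\gamma_m\in H^*_{\nr}(K)$ of positive even degrees.
\end{theorem}

\begin{proof}
Let $I$ be the set of homogeneous elements of $H^*_{\nr}(K)$ of positive even degree. Its elements commute with each other. By Lemma~\ref{lem: facts}(1) and (2), $I$ is closed under products and
\begin{equation}\label{eq: trace zero}
\cores_{K/K_0}\gamma=0\qquad\text{for all }\gamma\in I.
\end{equation}

We work with finite \'etale $K_0$-schemes, whose cohomology is the product of the cohomology rings of their residue fields. A morphism $f$ between such schemes induces a restriction $f^*$ and a corestriction $f_*$, which satisfy the projection formula and base change. Put $S:=\Spec K$. For $l\geq 0$, let $S_l$ be the open and closed subscheme of the $(l+1)$-fold fibre product of $S$ over $K_0$ that parametrizes tuples $(y_0,\dots,y_l)$ of pairwise distinct geometric points. Let $q_0,\dots,q_l:S_l\to S$ be the projections. For $\gamma_1,\dots,\gamma_l\in I$, we set
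$$\Phi_l(\gamma_1,\dots,\gamma_l):=q_{0*}\big(q_1^*\gamma_1\cup\cdots\cup q_l^*\gamma_l\big)\in H^*(K).$$
In particular, $S_0=S$ and $\Phi_0=1$. We claim that
\begin{equation}\label{eq: factorial}
\Phi_l(\gamma_1,\dots,\gamma_l)=(-1)^l\,l!\cdot\gamma_1\cup\cdots\cup\gamma_l.
\end{equation}

Let $l\geq 1$, and let $f:S_l\to S_{l-1}$ forget the last point. The scheme $S_{l-1}\times_{K_0}S$ is the disjoint union of $S_l$ and the graphs of the maps $q_0,\dots,q_{l-1}:S_{l-1}\to S$. Pull $\gamma_l$ back from $S$ to this scheme, and push it forward to $S_{l-1}$. By base change, the result is the pullback of $\cores_{K/K_0}\gamma_l$, which vanishes by \eqref{eq: trace zero}. Hence
$$f_*q_l^*\gamma_l=-\sum_{i=0}^{l-1}q_i^*\gamma_l\qquad\text{in } H^*(S_{l-1}).$$
The projection formula now gives
\begin{align*}
\Phi_l(\gamma_1,\dots,\gamma_l)={}&-\gamma_l\cup\Phi_{l-1}(\gamma_1,\dots,\gamma_{l-1})\\
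&-\sum_{i=1}^{l-1}\Phi_{l-1}(\gamma_1,\dots,\gamma_i\cup\gamma_l,\dots,\gamma_{l-1}).
\end{align*}
By induction, each of these $l$ terms is equal to $(-1)^l(l-1)!\cdot\gamma_1\cup\cdots\cup\gamma_l$. This proves \eqref{eq: factorial}.

If $[K:K_0]\leq m$, then $S$ does not have $m+1$ distinct geometric points over $K_0$. So $S_m$ is empty and $\Phi_m=0$. The theorem follows from \eqref{eq: factorial} with $l=m$.
\end{proof}

\section{Symbols of $p$-adic exponentials: Proof of Theorem~\ref{thm: nonvanishing intro}}

In this section, $N=p^e$. We construct a torsor on which a product of unramified classes can be computed.

\subsection{Two lemmas on exponentials}

Let $\C_p$ be the completion of an algebraic closure of $\Q_p$, with $|p|=1/p$, and let $\cO$ be its valuation ring. We fix an isomorphism of abstract fields $\C\cong\C_p$. Let
$$A:=\C_p\langle T_1,\dots,T_n\rangle$$
be the Tate algebra of power series whose coefficients tend to zero. It is complete for the Gauss norm, which is the maximum of the absolute values of the coefficients. This norm is multiplicative, so it extends to an absolute value on the fraction field $L$ of $A$. Let $A^\circ\subset A$ and $L^\circ\subset L$ be the subrings of elements of norm at most one.

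Fix $\varepsilon\in\C_p$ with $0<|\varepsilon|<p^{-1/(p-1)}$. For $f\in A^\circ$, the series $\exp(\varepsilon f)$ converges to a unit of $A$. We obtain an additive map
$$\chi:A^\circ\to H^1(L),\qquad \chi(f):=\big(\exp(\varepsilon f)\big).$$
The first lemma says that cup products of these classes obey linear algebra over $\cO$, and not just over $\Z$.

\begin{lemma}\label{lem: balanced}
There is an additive map $\bigwedge^2_{\cO}A^\circ\to H^2(L)$ that sends $f\wedge g$ to $\chi(f)\cup\chi(g)$.
\end{lemma}

\begin{proof}
Put $B(f,g):=\chi(f)\cup\chi(g)$. This pairing is biadditive, and $B(g,f)=-B(f,g)$. We claim that
\begin{equation}\label{eq: Tsen}
B(f,cf)=0\qquad\text{for all } f\in A^\circ,\ c\in\cO.
\end{equation}
If $h\in A$ and $|h|<|N|\,p^{-1/(p-1)}$, then $1+h$ is the $N$-th power of $\exp(N^{-1}\log(1+h))\in A$. So if $Q$ is a sufficiently long partial sum of the exponential series, then both
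$$Q(\varepsilon f)/\exp(\varepsilon f)\quad\text{and}\quad Q(\varepsilon cf)/\exp(\varepsilon cf)$$
are $N$-th powers in $L^\times$. It follows that $\chi(f)$ and $\chi(cf)$ both come from the subfield $\C_p(f)$ of $L$. This subfield has transcendence degree at most one over the algebraically closed field $\C_p$, so $H^2(\C_p(f))=0$ by Tsen's theorem. This proves \eqref{eq: Tsen}.

Expanding $B(f+g,c(f+g))=0$ and using \eqref{eq: Tsen}, we get $B(f,cg)+B(g,cf)=0$, that is, $B(f,cg)=B(cf,g)$. Hence $B$ factors through $A^\circ\otimes_{\cO}A^\circ$. The kernel of the map from this tensor product onto $\bigwedge^2_{\cO}A^\circ$ is generated as a group by the elements $f\otimes cf$, and these are killed by \eqref{eq: Tsen}.
\end{proof}

\begin{lemma}\label{lem: Jacobian}
Let $d$ be an integer such that $|d|\cdot|\varepsilon|^n>|N|$. Then
$$d\cdot\chi(T_1)\cup\cdots\cup\chi(T_n)\neq 0\quad\text{in } H^n(L).$$
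\end{lemma}

\begin{proof}
The derivation $\partial_a:=\partial/\partial T_a$ of $A$ does not increase the Gauss norm, and it extends to $L$. Writing $f\in L^\times$ as a quotient of two elements of $A$, we see that $\partial_af/f\in L^\circ$. For $f_1,\dots,f_n\in L^\times$, we put
$$J(f_1,\dots,f_n):=\det\Big(\frac{\partial_af_b}{f_b}\Big)_{1\leq a,b\leq n}\in L^\circ.$$
This is a homomorphism in each argument. It vanishes if $f_b+f_{b'}=1$ for some $b\neq b'$, because two columns are then proportional. So $J$ induces a homomorphism on Milnor $K$-theory,
$$J:K^M_n(L)/N\to L^\circ/NL^\circ.$$
By the norm residue theorem \cite{Voe11}, the map $\{f_1,\dots,f_n\}\mapsto(f_1)\cup\cdots\cup(f_n)$ identifies $K^M_n(L)/N$ with $H^n(L)$. Since
$$J\big(\exp(\varepsilon T_1),\dots,\exp(\varepsilon T_n)\big)=\varepsilon^n,$$
the class in the statement is sent to $d\varepsilon^n$. By assumption, $d\varepsilon^n\notin NL^\circ$.
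\end{proof}

\subsection{Construction of the torsor}

Let $P$ be a central extension as in \eqref{eq: extension}. By a \emph{coordinate class} of $P$, we mean the inflation to $H^2(P,\Z/N)$ of one of the classes $x_a\cup x_b$ with $a<b$.

\begin{proposition}\label{prop: torsor}
Let $P$ be a central extension as in \eqref{eq: extension} with $s\leq 2r-4$, and assume \eqref{eq: range}. Then there exist a coordinate class $\alpha$ of $P$, a field $L\supset\C$, and homomorphisms $\sigma_1,\dots,\sigma_m:\Gamma_L\to P$ such that
$$m!\cdot\sigma_1^*\alpha\cup\cdots\cup\sigma_m^*\alpha\neq 0\quad\text{in } H^{2m}(L).$$
\end{proposition}

\begin{proof}
The Grassmannian of planes in $\C_p^r$ is projective of dimension $2r-4$, and each $\omega^i$ is a linear form in its Pl\"ucker coordinates. Since $s\leq 2r-4$, there is a plane $W\subset\C_p^r$ on which all the $\omega^i$ vanish. Choose $a_0<b_0$ such that the corresponding Pl\"ucker coordinate of $W$ has maximal absolute value, and let $u,w$ be the basis of $W$ with
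$$(u_{a_0},u_{b_0})=(1,0),\qquad (w_{a_0},w_{b_0})=(0,1).$$
Up to sign, the remaining coordinates of $u$ and $w$ are Pl\"ucker coordinates of $W$ divided by the chosen one. Hence $u,w\in\cO^r$. Let $\alpha$ be the inflation of $x_{a_0}\cup x_{b_0}$.

We use the field $L$ above with $n=2m$. By \eqref{eq: range} and the equality $|\C_p^\times|=p^{\Q}$, we can choose $\varepsilon$ such that
\begin{equation}\label{eq: choice of epsilon}
|\varepsilon|<p^{-1/(p-1)}\qquad\text{and}\qquad |m!|\cdot|\varepsilon|^{2m}>|N|.
\end{equation}
Fix $j\in\{1,\dots,m\}$, and put $f_a:=u_aT_{2j-1}+w_aT_{2j}\in A^\circ$ for $1\leq a\leq r$. For every $i$, we have
$$\sum_{a<b}\omega^i_{ab}\,f_a\wedge f_b=\omega^i(u,w)\cdot T_{2j-1}\wedge T_{2j}=0\qquad\text{in }{\textstyle\bigwedge^2_{\cO}}A^\circ.$$
By Lemma~\ref{lem: balanced}, the homomorphism
$$\big(\chi(f_1),\dots,\chi(f_r)\big):\Gamma_L\to(\Z/N)^r$$
satisfies \eqref{eq: relations}. By Lemma~\ref{lem: lifting}, it lifts to a homomorphism $\sigma_j:\Gamma_L\to P$. Since $f_{a_0}=T_{2j-1}$ and $f_{b_0}=T_{2j}$, we have $\sigma_j^*\alpha=\chi(T_{2j-1})\cup\chi(T_{2j})$. Therefore
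$$\sigma_1^*\alpha\cup\cdots\cup\sigma_m^*\alpha=\chi(T_1)\cup\cdots\cup\chi(T_{2m}).$$
This class is not killed by $m!$, by \eqref{eq: choice of epsilon} and Lemma~\ref{lem: Jacobian}.
\end{proof}

We can now prove the general form of our result. Its first part contains Theorem~\ref{thm: nonvanishing intro}.

\begin{theorem}\label{thm: general}
Let $P$ be anisotropic of type $(r,s)$ with $s\leq 2r-4$, and assume \eqref{eq: range}. Let $V$ be a faithful representation of $G=P^m$. Let $X\to V/G$ be a dominant morphism of varieties whose generic fibre has a smooth closed point of degree prime to $p$. Then:
\begin{enumerate}
\item There are classes $\gamma_1,\dots,\gamma_m\in H^2_{\nr}(\C(X))$ such that $m!\cdot\gamma_1\cup\cdots\cup\gamma_m\neq 0$.
\item Every generically finite dominant rational map from $X$ to a retract rational variety has degree at least $m+1$. In particular, $\irr(X)\geq m+1$.
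\end{enumerate}
\end{theorem}

\begin{proof}
Take $\alpha$, $L$ and $\sigma=(\sigma_1,\dots,\sigma_m):\Gamma_L\to G$ as in Proposition~\ref{prop: torsor}. Let $\alpha_j\in H^2(G,\Z/N)$ be the pullback of $\alpha$ from the $j$-th factor, and put $c:=m!\cdot\alpha_1\cup\cdots\cup\alpha_m$. Then $\sigma^*c\neq 0$. By Lemma~\ref{lem: facts}(5), $\rho_V^*c\neq 0$ in $H^{2m}(\C(V)^G)$.

Let $\gamma_j$ be the restriction of $\rho_V^*\alpha_j$ to $\C(X)$. By Lemma~\ref{lem: facts}(4), we have $m!\cdot\gamma_1\cup\cdots\cup\gamma_m\neq 0$. Each $\gamma_j$ is the pullback of a coordinate class under a homomorphism $\Gamma_{\C(X)}\to P$, so it is unramified by Lemma~\ref{lem: unramified}. This proves (1).

Now (2) follows from (1), Theorem~\ref{thm: cup length} and Lemma~\ref{lem: facts}(3).
\end{proof}

\section{Explicit groups}

\subsection{Proof of Theorem~\ref{thm: main} and Corollary~\ref{cor: main}}

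It remains to exhibit anisotropic groups with $s\leq 2r-4$. We do so with $r=s=4$.

\begin{example}\label{ex: main group}
Let $N=p^e$. Let $U$ be the Heisenberg group of upper unitriangular $3\times 3$ matrices over $\Z/N$. It is a central extension of $(\Z/N)^2$ by $\Z/N$ whose commutator pairing is the determinant.

Choose a monic quadratic polynomial in $\Z[t]$ that is irreducible modulo $p$. Let $R$ be the quotient of $(\Z/N)[t]$ by this polynomial, and let $\theta\in R$ be the class of $t$. We identify $R$ with $(\Z/N)^2$ by the basis $1,\theta$. Note that $R/pR=\F_{p^2}$. Define four maps $R^2\to R$ by
$$\ell_1(x,y)=x,\quad \ell_2(x,y)=y,\quad \ell_3(x,y)=x+y,\quad \ell_4(x,y)=x+\theta y,$$
and set
$$P:=\big\{(z,g_1,g_2,g_3,g_4)\in R^2\times U^4\ \big|\ g_i\text{ lifts }\ell_i(z)\text{ for }1\leq i\leq 4\big\}.$$
Then $P$ is a central extension of $R^2=(\Z/N)^4$ by $(\Z/N)^4$. It has order $N^8$, and its commutator forms are $\det(\ell_i(z),\ell_i(w))$.

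We check that $P$ is anisotropic. Suppose that all four forms vanish modulo $p$ on a two-dimensional $\F_p$-subspace $W\subset\F_{p^2}^2$. This means that none of the maps $\ell_i:W\to\F_{p^2}$ is injective. For $i=1,2$, this shows that $W$ contains nonzero vectors $(0,y)$ and $(x,0)$, which then form a basis of $W$. For $i=3$ we get $x\in\F_p^\times\cdot y$, and for $i=4$ we get $x\in\F_p^\times\cdot\theta y$. Hence the image of $\theta$ in $\F_{p^2}$ lies in $\F_p$, a contradiction.

Finally, $U$ acts faithfully on the space of functions $\Z/N\to\C$, through translations and multiplications by characters. The projection $P\to U^4$ is injective, so $P$ has a faithful representation of dimension $4N$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The group $P$ of Example~\ref{ex: main group} is anisotropic of type $(4,4)$. We apply Theorem~\ref{thm: general} to the projection $(V/G)\times T\to V/G$. Its generic fibre has a smooth rational point, given by any smooth point of $T$.
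\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: main}]
We first note that $\irr(k(G))\geq\irr(\C(G))$ for every field $k$ of characteristic zero. Indeed, a dominant rational map from $\mathbf{A}^{|G|}_k/G$ to $\bP^{|G|}_k$ is defined over a finitely generated subfield of $k$. This subfield embeds in $\C$, and extending the ground field does not change the degree of the map.

For (1), take $e=\lceil 3m/(p-1)\rceil$. By Legendre's formula, $v_p(m!)<m/(p-1)$, so \eqref{eq: range} holds. We apply Theorem~\ref{thm: main} to the regular representation of $G=P^m$.

For (2), Bertrand's postulate gives a prime $p$ with $2m+1<p\leq 4m+2$. Then \eqref{eq: range} holds with $e=1$, and $|G|=p^{8m}$.

For (3), we may assume that $n\geq 50$. Let $p$ be the largest prime with $2p^2\leq n$, and take $e=1$ and $m=(p-3)/2$. Then \eqref{eq: range} holds. By Example~\ref{ex: main group}, $G_n:=P^m$ has a faithful representation of dimension $4mp\leq n$, hence also one of dimension $n$. Theorem~\ref{thm: main} gives $\sirr(\C^n/G_n)\geq(p-1)/2$, and $p=(1-o(1))\sqrt{n/2}$ by the prime number theorem.
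\end{proof}

\subsection{Wreath products}

The groups $P^m$ need many generators. The following variant avoids this by using the powers of a single Brauer class.

\begin{proposition}\label{prop: wreath}
Let $p>2m+1$ be a prime, and let $P$ be the group of Example~\ref{ex: main group} with $N=p$. Let $\Sigma$ be a transitive permutation group of degree $n\geq m$, and let $V$ be a faithful representation of $G=P^n\rtimes\Sigma$. Then $\sirr(V/G)\geq m+1$.
\end{proposition}

\begin{proof}
Take $\alpha$, $L$ and $\sigma:\Gamma_L\to P^m$ as in Proposition~\ref{prop: torsor}, and view $P^m$ as the product of the first $m$ factors of $P^n\subset G$. Let $G_1\subset G$ be the preimage of the stabilizer of the first letter. The first coordinate defines a homomorphism $\varphi:G_1\to P$. We put
$$c:=\cores_{G_1}^G\varphi^*\alpha\in H^2(G,\Z/p).$$
The class $\gamma:=\rho_V^*c$ is the corestriction of a class over $\C(V)^{G_1}$ that is unramified by Lemma~\ref{lem: unramified}. So $\gamma$ is unramified by Lemma~\ref{lem: facts}(2).

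By the double coset formula, the restriction of $c$ to $P^n$ is $\alpha_1+\cdots+\alpha_n$, where $\alpha_j$ is the pullback of $\alpha$ from the $j$-th factor. Since $p$ is odd and $\alpha$ is a product of two classes of degree one, we have $\alpha_j^2=0$. Thus
$$\sigma^*(c^m)=m!\cdot\sigma_1^*\alpha\cup\cdots\cup\sigma_m^*\alpha\neq 0.$$
By Lemma~\ref{lem: facts}(5), $\gamma^m\neq 0$. As $m!$ is invertible modulo $p$, Theorem~\ref{thm: cup length intro} gives $\irr(V/G)\geq m+1$. The same argument applies after adding trivial summands to $V$, which gives the bound on $\sirr(V/G)$.
\end{proof}

Taking $\Sigma=\Z/p$ and $m=(p-3)/2$ for $p\geq 5$, we obtain $p$-groups $G$ with at most nine generators and $\sirr(V/G)\geq(p-1)/2$.

\section{Further questions}

\subsection{The rate of growth}

Theorem~\ref{thm: main} gives only a lower bound, and we do not know the exact degree of irrationality in any of our examples. Moreover, for a fixed group $P$, the factor $m!$ in Theorem~\ref{thm: cup length} eventually vanishes modulo $N$.

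\begin{question}
Is there a single finite group $P$ such that $\irr(\C(P^m))$ tends to infinity with $m$? Can it grow exponentially?
\end{question}

\subsection{Abelian groups over $\Q$}

If $G$ is abelian, then $\C(G)$ is rational. So our method says nothing about the groups studied in \cite{Swa69,Les}.

\begin{question}
Is $\irr(\Q(\Z/p))$ unbounded as $p$ ranges over the primes?
\end{question}

\subsection{Positive characteristic}

The field $L$ in Proposition~\ref{prop: torsor} has characteristic zero and residue characteristic $p$, and both properties are needed in its construction.

\begin{question}
Let $k$ be an algebraically closed field of characteristic $\ell>0$. Is $\irr(k(G))$ unbounded as $G$ ranges over the finite groups of order prime to $\ell$?
\end{question}

\end{document}
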